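# The sharp density threshold in the one-phase problem for harmonic measure in ℝ³

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Alt–Caffarelli cone has the least volume density among all non-flat homogeneous solutions of the one-phase problem in $\mathbb R^3$. This is the analogue, for the Bernoulli problem, of the Marques–Neves theorem on the Clifford torus. It follows that, for a chord-arc domain in $\mathbb R^3$ whose Poisson kernel has logarithm in VMO, the unit normal is in VMO exactly when the complement fills uniformly more than the fraction $0.1664\ldots$ of small boundary balls. The constant is optimal. We also construct, for every $k\ge2$, a homogeneous solution whose zero phase has exactly $k$ components. This completes the answer to a question of Jerison and Kamburov.

## 1. Introduction

The one-phase problem for harmonic measure asks how much the Poisson kernel of a domain says about its boundary. Alt and Caffarelli [AC] proved that a sufficiently flat boundary is of class $C^{1,\beta}$ when the logarithm of the kernel is Hölder continuous. Kenig and Toro obtained the endpoint version. Below, $\sigma$ is surface measure, $\vec n$ is the outer unit normal, and $h$ is the Poisson kernel. The pole is in $\Omega$ if $\Omega$ is bounded, and at infinity otherwise.

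**Theorem A** ([KT]). *Let $\Omega\subset\mathbb R^d$ be a $\delta$-Reifenberg flat chord-arc domain, with $\delta$ small enough. Then $\log h\in\mathrm{VMO}(\sigma)$ if and only if $\vec n\in\mathrm{VMO}(\sigma)$.*

Azzam, Mourgoglou and Tolsa showed that in three dimensions flatness can be traded for connectivity of the exterior.

**Theorem B** ([AMT]). *Let $\Omega\subset\mathbb R^3$ be a chord-arc domain whose exterior is also chord-arc. If $\log h\in\mathrm{VMO}(\sigma)$, then $\vec n\in\mathrm{VMO}(\sigma)$.*

The geometric hypotheses in both theorems serve to exclude singular cones. By a *cone* we mean a function $U(x)=|x|\,u(x/|x|)$ on $\mathbb R^3$, with $u\geq0$, such that $D=\{u>0\}$ is a smooth connected subdomain of $S^2$ and
$$\Delta u+2u=0\ \text{ in }D,\qquad u=0,\ \ |\nabla u|=1\ \text{ on }\partial D.$$
We identify $U$ with $u$. The set $\{U>0\}$ is a chord-arc domain with $h\equiv1$. The *density* of the cone is $|D|/4\pi$, and its *holes* are the components of $S^2\setminus\overline D$.

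The *flat* cones $(e\cdot x)_+$, $|e|=1$, have density $1/2$. The cone of Alt and Caffarelli is $u_*=C(1-x_3\operatorname{artanh}x_3)_+$. It has two holes, and its density is the solution
$$\theta_*=0.83355\ldots\quad\text{of}\quad\theta\operatorname{artanh}\theta=1 .$$

A cone with one hole is flat [CJK]. Parise and Zhu [PZ] recently proved that $u_*$ is the only cone with two holes. Hines, Kolesar and McGrath [HKM] constructed cones with any sufficiently large number of holes, so there are infinitely many possible singularities. Two basic questions remain: how close to flat a singularity can be, and which topological types occur. We answer both.

**Theorem 1.1.** *Every non-flat cone in $\mathbb R^3$ has density at least $\theta_*$. Equality holds only for rotations of $u_*$.*

The Alt–Caffarelli theory gives some gap above $1/2$ by compactness, but we know of no earlier explicit value. Theorem 1.1 replaces the smallness assumption of Theorem A by an optimal one, with no connectivity assumption on the exterior.

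**Theorem 1.2.** *Let $\Omega\subset\mathbb R^3$ be a chord-arc domain with $\log h\in\mathrm{VMO}(\sigma)$. Then $\vec n\in\mathrm{VMO}(\sigma)$ if and only if*
$$\liminf_{r\to0}\ \inf_{x\in\partial\Omega}\frac{|B(x,r)\setminus\Omega|}{|B(x,r)|}>1-\theta_*=0.16644\ldots \tag{1.1}$$
*For the Alt–Caffarelli cone, the left side equals $1-\theta_*$.*

In particular, it suffices that the complement fill one sixth of every small boundary ball. We also obtain the optimal $\varepsilon$-regularity theorem for critical points of the Alt–Caffarelli functional.

**Corollary 1.3.** *Let $U$ be a variational solution of the one-phase problem in an open subset of $\mathbb R^3$. If $\{U>0\}$ has Lebesgue density less than $\theta_*$ at a free boundary point, then the free boundary is smooth near that point.*

Jerison and Kamburov [JK] asked for cones with $k$-fold symmetry about an axis. The gluing construction of [HKM] gives them for large $k$. Its authors also predicted a family with all holes on the equator.

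**Theorem 1.4.** *For every $k\ge2$ there is a cone with exactly $k$ holes, all centered on the equator, which is invariant under the rotation by $2\pi/k$ about the $x_3$-axis.*

Most of the paper is devoted to Theorem 1.1. The scheme is that of Marques and Neves [MN]: a four-parameter canonical family, a degree computation, min-max, and a classification in low index as in Urbano [Ur]. The main new step is to find a canonical family for the Bernoulli problem. We let the Möbius group act on $u$ with weight $-1$, as in Laguerre geometry, and we replace parallel surfaces by the flow of
$$\partial_tw=\tfrac12\big(1+w^2+|\nabla w|^2\big).$$
Proposition 4.2 bounds the energy along this flow by a Möbius invariant quantity. It plays the role of the inequality of Ros [Ro] used in [MN]. The proof of Theorem 1.4 is independent. It maximizes the area of convex holes.

The Möbius invariance is special to $S^2$, and we do not determine the least density in higher dimensions.

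## 2. Preliminaries

We use the definitions of [AMT]. A *chord-arc domain* has interior and exterior corkscrews, interior Harnack chains, and an AD-regular boundary. A function is in $\mathrm{VMO}(\sigma)$ if its mean oscillation on balls of radius $r$ tends to zero with $r$, uniformly in the center. For functions on $S^2$, the symbols $\nabla$ and $\Delta$ are spherical.

Following Kriventsov and Weiss [KW], a *variational solution* is a pair $(U,\chi)$ with the following properties. The function $U\ge0$ is Lipschitz, and $C^2$ where positive. The function $\chi$ takes values in $\{0,1\}$ and satisfies $\chi\ge1_{\{U>0\}}$. Finally,
$$\int(|\nabla U|^2+\chi)\operatorname{div}\xi-2\,\nabla U\cdot D\xi\,\nabla U=0$$
for all compactly supported Lipschitz vector fields $\xi$. We use three facts from [KW]; the monotonicity formula is due to Weiss [We].

- **(V1)** $U$ is harmonic where positive. On a connected open set, either $\chi=1_{\{U>0\}}$ a.e., or $U\equiv0$ and $\chi$ is constant.
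- **(V2)** The quantity
$$\Theta(y,r)=\frac1{|B_1|}\Big(r^{-3}\int_{B(y,r)}(|\nabla U|^2+\chi)-r^{-4}\int_{\partial B(y,r)}U^2\Big)$$
is nondecreasing in $r$. It is constant only if $U$ is homogeneous of degree one about $y$. On $\{U=0\}$, the limit $\Theta(y)=\Theta(y,0+)$ is upper semicontinuous and equals the Lebesgue density of $\{\chi=1\}$.
- **(V3)** Locally bounded, uniformly Lipschitz sequences of variational solutions subconverge in $H^1_{loc}\times L^1_{loc}$ to variational solutions. Blow-ups are homogeneous, and so are blow-downs of globally Lipschitz solutions.

**Lemma 2.1.** *Suppose that at every free boundary point $y$ of a variational solution, $\Theta(y)<1$ and every nonzero blow-up is flat. Then the free boundary is smooth and $U$ is a classical solution.*

*Proof.* By (V1), $\Theta$ takes only the values $0$ and $1/2$ on the free boundary. If $\Theta(y)=0$, then $\Theta$ vanishes at all nearby free boundary points. Some of these are touched by a ball in $\{U>0\}$, and there Hopf's lemma gives a nonzero blow-up. This is a contradiction. So all blow-ups are flat, and hence $U$ is a viscosity solution.

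Let a blow-up sequence converge to $(e\cdot x)_+$. Since $\Theta(y',r)\ge1/2$ at every free boundary point $y'$, the free boundaries stay away from compact subsets of $\{e\cdot x<0\}$. As $\chi\to0$ there, the rescaled functions eventually vanish on such sets. De Silva's theorem that flat viscosity solutions are regular [DS] now applies. ∎

**Lemma 2.2.** *A homogeneous variational solution in $\mathbb R^3$ with $0<\Theta(0)<1$ is a cone of density $\Theta(0)$.*

*Proof.* At a free boundary point $y\ne0$ we have $\Theta(y)\le\Theta(y,\infty)=\Theta(0)<1$. A nonzero blow-up at $y$ is invariant in the direction $y$, so it is positive on one or two half-spaces. Two would give density $1$. With one, stationarity forces slope $1$. So Lemma 2.1 applies away from the origin.

Each component of $D$ has first Dirichlet eigenvalue $2$, hence area at least $2\pi$ by Faber–Krahn. Thus $D$ is connected. ∎

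For $0\le v\in H^1(S^2)$, put
$$q(v)=\int|\nabla v|^2-2v^2,\qquad J(v)=q(v)+|\{v>0\}| .$$
A cone satisfies $q(u)=0$ and $J(u)=|D|$.

## 3. The second variation at a cone

Let $u$ be a non-flat cone with $k$ holes, and let $\nu$ be the inner normal of $D$. On $\overline D$ put
$$X=\nabla u+ux,\qquad R=dX=\nabla^2u+uI .$$
Thus $X$ is the Euclidean gradient of $U$, and its components are harmonic on $D$. The tensor $R$ is symmetric, trace-free and Codazzi, so it is the real part of a holomorphic quadratic differential. Hence $X$ is a branched minimal immersion with normal $x$. This correspondence is well known; see [So, HKM].

On $\partial D$ we have $X=\nu$. Differentiating $|X|=1$ along $\partial D$ shows that $R\nu=-\kappa\nu$ for some function $\kappa$. Thus
$$\partial_\nu X=-\kappa X\ \text{ on }\partial D,\qquad \int_D|R|^2=\int_{\partial D}\kappa. \tag{3.1}$$
Since $X$ is not constant, the maximum principle and Hopf's lemma give $|X|\le1$ and $\kappa>0$. So the quadratic differential is real and nonzero on $\partial D$, and it has $2k-4$ zeros in $D$. In particular $k\ge2$.

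The components of $X$ are linearly independent. Indeed, if $a\cdot X\equiv0$, then $a$ is parallel to $x$ wherever $R(x)\neq0$, which forces $a=0$.

Define
$$S(\phi)=\int_D|\nabla\phi|^2-\int_{\partial D}\kappa\phi^2,\qquad Q(\phi)=S(\phi)-2\int_D\phi^2 .$$
Fix a smooth extension $\hat u$ of $u|_D$ that is negative outside $\overline D$.

**Lemma 3.1.** *If $v_p$ is a smooth family of smooth functions with $v_0=\hat u$, then $J((v_p)_+)$ is smooth near $p=0$. It is critical there, with Hessian $2Q(\partial_pv)$. Moreover, $Q$ is negative definite on the span of $X_1,X_2,X_3$ and $V=1+|X|^2$, which has dimension four.*

*Proof.* The first variation is
$$-2\int_{\{v>0\}}(\Delta v+2v)\dot v+\int_{\{v=0\}}\frac{1-|\nabla v|^2}{|\nabla v|}\,\dot v .$$
It vanishes at $p=0$. If $\dot v=\phi$, the slope on the moving boundary changes at the rate $\partial_\nu\phi+\kappa\phi$. Differentiating once more therefore gives $2Q(\phi)$.

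By (3.1), each $X_i$ is in the kernel of $S$. Also $|\nabla V|^2=4|R\nabla u|^2\le2|R|^2$, and $V=2$ on $\partial D$. So $S(V)\le-2\int\kappa<0$. Therefore
$$Q(a\cdot X+\tau V)=\tau^2S(V)-2\int(a\cdot X+\tau V)^2<0$$
unless $a=0$ and $\tau=0$. ∎

**Proposition 3.2.** *If $u$ is not a rotation of $u_*$, then $Q$ is negative definite on a five-dimensional space of smooth functions.*

*Proof.* Consider the Steklov problem $\Delta\phi=0$ in $D$, $-\partial_\nu\phi=\mu\kappa\phi$ on $\partial D$. The $X_i$ are eigenfunctions with eigenvalue $1$. Let $\mu_1$ be the first positive eigenvalue.

If $\mu_1<1$, then the constants, a first eigenfunction and the $X_i$ span a five-dimensional space on which $S\le0$. There $Q$ is negative definite.

Suppose that $\mu_1=1$. By Courant's theorem, every nonzero $a\cdot X$ has exactly two nodal domains. If $R(p)=0$, choose $a\ne0$ with $a\cdot X(p)=0$. Then $a\cdot X$ vanishes to second order at $p$, so at least four nodal sectors of alternating sign meet there. As $D$ is planar, the Jordan curve theorem gives at least three nodal domains, a contradiction.

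Thus $R$ has no zeros, and $k=2$. So $X$ is an immersed free boundary minimal annulus in the unit ball whose coordinates are first Steklov eigenfunctions. Fraser and Schoen [FS] proved that such an annulus is the critical catenoid. Its support function $u=X\cdot x$ is a rotation of $u_*$. ∎

This use of the Steklov spectrum follows the treatment of free boundary minimal surfaces of index four in [De].

## 4. An inequality for parallel functions

In this section $w=\hat w_+$, where $\hat w\in C^\infty(S^2)$ and $|\nabla\hat w|=1$ on $\{\hat w=0\}$. We assume that $D=\{w>0\}$ is connected and has $k\geq1$ boundary curves. No equation is imposed.

Define $X$, $R$ and $V=1+|X|^2$ from $w$ as above. Let $r_1\ge r_2$ be the eigenvalues of $R$, and put
$$\mathcal W(w)=J(w)+\frac12\int_D(r_1+r_2)^2 .$$

**Lemma 4.1.** $\displaystyle\mathcal W(w)=2\pi(2-k)+\frac12\int_D(r_1-r_2)^2.$

*Proof.* Let $k_g$ be the geodesic curvature of $\partial D$. Reilly's formula gives
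$$2\int_D\det\nabla^2w=\int_D|\nabla w|^2+\int_{\partial D}k_g .$$
Since $r_1r_2=\det\nabla^2w+w\Delta w+w^2$, it follows that $2\int r_1r_2=\int k_g-q(w)$. By Gauss–Bonnet, $J(w)+2\int r_1r_2=2\pi(2-k)$. ∎

### 4.1. The flow

Let $T=2\operatorname{arccot}(\max w)$. For $t\in(-\pi,T)$, $t\ne0$, write $c=\cot(t/2)$ and
$$F_t(x,y)=-c+\frac{(1+c^2)(1+x\cdot y)}{2(c-w(y))}.$$
Define
$$\tilde w_t(x)=\max_{y\in\overline D}F_t(x,y)\quad(t>0),\qquad \tilde w_t(x)=\min_{y\in S^2}F_t(x,y)\quad(t<0).$$
Put $w_t=(\tilde w_t)_+$, $w_0=w$ and $D_t=\{w_t>0\}$.

A direct computation shows that $F_t(y,y)=\tan(\arctan w(y)+t/2)$, and that for each $y$ the function $F_t(\cdot,y)$ solves
$$\partial_tF=\tfrac12\big(1+F^2+|\nabla F|^2\big). \tag{4.1}$$
Consequently $w_t$ is nondecreasing in $t$, it vanishes for $t$ near $-\pi$, and $|D_t|\to4\pi$ as $t\uparrow T$.

Let $x\in D_t$, and let the extremum be attained at $y$. We call $y$ a *contact point* at time $t$. The affine function
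$$\ell(z)=c-\mu(1+x\cdot z),\qquad\mu=\frac{c-w(y)}{1+x\cdot y},$$
then touches $w$ at $y$. It does so from above on $\overline D$ if $t>0$, and from below on $S^2$ if $t<0$.

Put $Y=\nabla\ell(y)+w(y)y$. Then $\ell(z)=Y\cdot z+r(1-y\cdot z)$, where $r=c-\mu$ and $\mu x=ry-Y$. Using $|x|=1$, we find
$$r=\frac{c^2-|Y|^2}{2(c-w(y))},\qquad w_t(x)=\frac{(c^2-1)\,w(y)+c\,(1-|Y|^2)}{|cy-Y|^2}. \tag{4.2}$$

If $w(y)=0$, the touching condition gives $|Y|\ge1$ for $t>0$ and $|Y|\le1$ for $t<0$. In either case (4.2) contradicts $w_t(x)>0$. Hence $y\in D$ and $Y=X(y)$. So $x=x_t(y)$ is determined by $y$ and $t$, and it depends smoothly on them, also across $t=0$.

In (4.2), $r$ is strictly increasing in $c$. The last numerator is a quadratic polynomial in $c$ with one root of each sign. So if $y$ is a contact point at time $t$, then for $s$ strictly between $0$ and $t$ it is the only contact point of $x_s(y)$, and the contact is nondegenerate.

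Let $\tau_-(y)<0<\tau_+(y)$ be the extreme contact times of $y$. For $s$ between them, $w_s$ is smooth near $x_s(y)$ and solves (4.1). Differentiating (4.1) in $y$ shows that $x_s(y)$ is a characteristic: $\dot x=-\nabla w_s(x)$.

For small $|t|$, the same construction applied to $\hat w$, with $y$ ranging over $S^2$, gives the classical solution $\hat w_t$ of (4.1). Since $1-|X|^2=O(|\hat w|)$, formula (4.2) shows that $\hat w_t(x_t(y))$ has the sign of $\hat w(y)$. Therefore
$$w_t=(\hat w_t)_+\quad\text{for small }|t|. \tag{4.3}$$

### 4.2. The inequality

**Proposition 4.2.** *We have $J(w_t)\le\mathcal W(w)$ for all $t$. Suppose moreover that $r_1\not\equiv r_2$. Then for each $t_1>0$ there is $c_1>0$ such that $J(w_t)\le\mathcal W(w)-c_1$ whenever $|t|\ge t_1$. The constant $c_1$ is uniform under small smooth perturbations of $\hat w$.*

*Proof.* Fix $y\in D$, and evaluate all quantities along its characteristic. Equation (4.1) reads $\partial_sw=V/2$, and $\nabla V=2R\nabla w$. Using the Codazzi identity for $R$, we obtain in a parallel frame
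$$\dot V=wV,\qquad \dot R=R^2-wR+\tfrac12VI .$$
So the eigendirections of $R$ are parallel, and the order $r_1\ge r_2$ is preserved.

The differential of $x_s$ stretches these directions by factors $j_i>0$, with $\dot j_i=(w-r_i)j_i$ and $j_i(0)=1$. The numbers $\rho_i=r_ij_i$ then satisfy $\dot\rho_i=\frac12Vj_i$. Define
$$E_y(s)=Vj_1j_2-3w(y)^2-3\int_0^swVj_1j_2\,ds' .$$
Then
$$\dot E_y=-(r_1+r_2)Vj_1j_2=-2\frac{d}{ds}(\rho_1\rho_2).$$

Let $\delta=\rho_1-\rho_2$. We have $j_1\le j_2$ for $s>0$ and $j_1\ge j_2$ for $s<0$. Hence $\delta$ decreases as $|s|$ grows, and strictly so if $r_1>r_2$. If $\rho_1\rho_2<0$, then $\rho_1>0>\rho_2$. So in all cases $-4\rho_1\rho_2\le\delta_+^2$. With $r_1,r_2$ now evaluated at $s=0$, it follows that
$$E_y(s)\le E_y(0)+2r_1r_2+\tfrac12\delta(s)_+^2\le E_y(0)+\tfrac12(r_1+r_2)^2 . \tag{4.4}$$
The integral of the right side over $D$ is $\mathcal W(w)$.

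Now let $t>0$; the case $t<0$ is identical, with $\tau_-$ in place of $\tau_+$. The map $x_s$ is injective on $\{\tau_+>s\}$, and its image covers $D_s$ except for a subset of $x_s(\{\tau_+=s\})$. This exceptional set is null for all but countably many $s$. Also
$$J(w_t)=\int_{D_t}V-3\int w_t^2,\qquad \int w_t^2=\int w^2+\int_0^t\!\int_{D_s}w_sV\,ds .$$
Change variables in these integrals. For all but countably many $t$, we find that $J(w_t)$ is an integral over $y\in D$, with the following integrand.

- If $\tau_+(y)>t$, it is $E_y(t)$.
- If $\tau_+(y)\le t$, it is $-3w(y)^2-3\int_0^{\tau_+}wVj_1j_2$. This is at most $\limsup_{s\uparrow\tau_+}E_y(s)$, because $Vj_1j_2>0$.

So (4.4) gives $J(w_t)\le\mathcal W(w)$. The remaining values of $t$ follow from the lower semicontinuity of $J$ under uniform convergence.

For the strict inequality, choose $t_2<t_1$ so small that $|\tau_\pm|>t_2$ on $D$, as in (4.3). For $|t|\ge t_1$ we may replace $\delta(s)$ in (4.4) by $\delta(\pm t_2)$. This gains
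$$\frac12\int_D\big(\delta(0)^2-\delta(\pm t_2)_+^2\big)>0,$$
a quantity that depends continuously on $\hat w$. ∎

## 5. The canonical family of a cone

Fix a non-flat cone $u$ with $k$ holes. For $b\in\mathbb R^3$ and $x\in S^2$, put
$$L_bx=x+b+\frac{(b\cdot x)\,b}{1+\sqrt{1+|b|^2}},\qquad w_b=U\circ L_b .$$
Let $\hat w_b$ be defined in the same way from the homogeneous extension of $\hat u$.

The map $\Phi_b=L_b/|L_b|$ is a Möbius transformation with conformal factor $1/|L_b|$, and $w_b=|L_b|\,u\circ\Phi_b$. So $w_b$ satisfies the hypotheses of Section 4. By the chain rule,
$$\nabla^2w_b+w_bI=|L_b|\,\Phi_b^*R+(b\cdot X\circ\Phi_b)\,I .$$
The first term is trace-free, and its $L^2$ norm does not depend on $b$. By Lemma 4.1,
$$\mathcal W(w_b)=\mathcal W(u)=|D|,\qquad J(w_b)=|D|-2\int_{\{w_b>0\}}(b\cdot X\circ\Phi_b)^2 . \tag{5.1}$$

Let $w_{b,t}$, for $-\pi<t<T_b$, be the flow of $w_b$, and let $D_{b,t}=\{w_{b,t}>0\}$.

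The map $(b,t)\mapsto w_{b,t}$ is continuous both in $C^0$ and in $H^1$. Near $t=0$ this follows from (4.3). For $t\neq0$, the functions $\tilde w_{b,t}$ vary continuously in $C^0$ and are locally uniformly semiconvex or semiconcave. So they vary continuously in $H^1$ too.

**Lemma 5.1.** *There are $N>1$ and a continuous map $g:\{|b|\ge N\}\to S^2$, of degree $1-k$ on each sphere centered at $0$, with the following property. For each $|b|\ge N$ there is $t$ such that*
$$\{x:g(b)\cdot x>-\tfrac1{10}\}\subset D_{b,t}\subset\{x:g(b)\cdot x>-\tfrac15\}.$$

*Proof.* Write $b=|b|e$ and $m=|b|\hat u(e)$. Let $g(b)$ be the direction of $\nabla\hat u(e)+me$, which never vanishes. As a map of $e$, its fixed points are the zeros of $\nabla u$ in $D$. Their total index is $2-k$, by the Poincaré–Hopf theorem. The Lefschetz formula gives $\deg g=1-k$.

It suffices to verify the inclusions eventually along any sequence with $|b|\to\infty$ for which $e$, $g$ and $m\in[-\infty,\infty]$ converge. Write $\lim m=-\cot\alpha$, with $\alpha\in[0,\pi]$.

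Let $x^\perp$ be the component of $x$ orthogonal to $e$. Then $L_bx=x^\perp+\lambda e$, where $|\lambda-|b|(1+e\cdot x)|\le1/|b|$. Taylor's formula gives, locally uniformly away from $-e$,
$$\hat w_b(x)=m(1+e\cdot x)+\nabla\hat u(e)\cdot x+o(1).$$
Since $U$ is $1$-Lipschitz, we also have everywhere
$$w_b(x)\le|x^\perp|+m_+(1+e\cdot x)+1/|b| .$$
There are three cases.

- If $0<\alpha<\pi$, then $w_b\to\big((g\cdot x-\cos\alpha)/\sin\alpha\big)_+$ uniformly, and $\overline{\{w_b>0\}}$ converges to the closed cap of radius $\alpha$ about $g$.
- If $\alpha=0$, then $g=-e$, $w_b\to0$ uniformly, and $\overline{\{w_b>0\}}$ shrinks to $g$.
- If $\alpha=\pi$, then $g=e$, $w_b\to\infty$ locally uniformly away from $-e$, and the zeros of $w_b$ converge to $-e$.

Choose $t\ne0$ with $\alpha+t\in(0,\pi)$ and $\cos(\alpha+t)\in(-\frac15,-\frac1{10})$. In each case $t<T_b$ eventually, and $\tilde w_{b,t}$ converges uniformly. The limit is positive on the open cap of radius $\alpha+t$ about $g$, and negative outside its closure.

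In the last two cases this is read off from $F_t(x,-e)$ with $w=0$. In the first case it holds because (4.1) turns $(g\cdot x-\cos\alpha)/\sin\alpha$ into the same function with $\alpha+t$ in place of $\alpha$. ∎

**Lemma 5.2.** *There is a family $\gamma(b,t)\geq0$, for $|b|\le N+1$ and $-\pi<t<T_b$, which is continuous in $H^1$, nondecreasing in $t$, and equal to $w_{b,t}$ outside a small neighborhood of $(0,0)$. It satisfies $\sup J(\gamma)\le|D|$. If $u$ is not a rotation of $u_*$, the inequality can be made strict.*

*Proof.* By Proposition 4.2 and (5.1), the family $w_{b,t}$ itself satisfies $J\le|D|$.

Outside any neighborhood of $(0,0)$, its energy is bounded away from $|D|$. For small $|t|$, this follows from (5.1), (4.3) and the independence of the $X_i$. For the other values of $t$, it follows from the second part of Proposition 4.2.

Suppose that $u$ is not a rotation of $u_*$. Near $(0,0)$ we have $w_{b,t}=(\hat w_{b,t})_+$, and the derivatives of $\hat w_{b,t}$ at $(0,0)$ are $X_1,X_2,X_3$ and $V/2$. By Proposition 3.2, there is $\phi\in C^\infty(S^2)$ that is $Q$-orthogonal to these four functions and has $Q(\phi)<0$. By Lemma 3.1, near the origin,
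$$J\big((\hat w_{b,t}+s\phi)_+\big)\le|D|-c_2(|b|^2+t^2+s^2).$$
Take a cutoff $\zeta(b,t)$ with small support and $\zeta(0,0)=1$. On its support, replace $w_{b,t}$ by $(\hat w_{b,t}+s\zeta\phi)_+$. For small $s>0$ this preserves monotonicity, because $\partial_t\hat w_{b,t}\ge1/2$. ∎

**Proposition 5.3.** *Let $\max(\sup J(\gamma),12\pi/5)<A<4\pi$. There is a continuous map $b\mapsto v_b\in H^1(S^2)$, defined for $|b|\le N+1$, such that*
$$v_b\ge0,\qquad q(v_b)<0,\qquad|\{v_b>0\}|\le A,$$
*and $v_b=(g(b)\cdot x+\frac1{10})_+$ when $|b|=N+1$.*

*Proof.* Let $\eta=A-\sup J(\gamma)$, and fix $b$ with $|b|\le N$. The continuous function $t\mapsto q(\gamma(b,t))$ vanishes near $-\pi$. It is negative somewhere, since $J\le A$ while the area of $\{\gamma>0\}$ tends to $4\pi$. So it takes a value in $(-\eta,0)$.

This is an open condition in $b$, and it implies $|\{\gamma(b,t)>0\}|\le A$. Cover $\{|b|\le N\}$ by finitely many open sets $O_i\subset\{|b|<N+1\}$, each with a time $t_i$ at which the condition holds. On $O_i$, put $z_i(b)=\gamma(b,t_i)$.

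On $O_0=\{|b|>N\}$, put $z_0(b)=(g(b)\cdot x+\frac1{10})_+$. Then $q(z_0)<0$. By Lemma 5.1, $\{z_0>0\}$ lies in some $D_{b,t}$ of area at most $12\pi/5$.

Take a subordinate partition of unity $\{\vartheta_i^2\}$ and set
$$v_b=\Big(\sum_i\vartheta_i(b)^2z_i(b)^2\Big)^{1/2}.$$
By Cauchy–Schwarz, $q(v_b)\le\sum\vartheta_i^2q(z_i)<0$. The sets $\{\gamma(b,t)>0\}$ are nested in $t$, so $|\{v_b>0\}|\le A$. ∎

## 6. The min-max argument

**Proposition 6.1.** *With $A$ as in Proposition 5.3, there is a cone whose domain $D'$ satisfies $8\pi/3\le|D'|\le A$. In particular, it is not flat.*

We use the semilinear regularization of [BCN]. It was applied to mountain pass solutions in [JP].

*Proof.* Let $\beta$ be smooth, with $\beta=0$ on $(-\infty,0]$, $\beta=1$ on $[1,\infty)$, and $\beta'>0$ on $(0,1)$. For small $\varepsilon>0$, define on $H^1(S^2)$
$$J_\varepsilon(v)=\int|\nabla v|^2+f_\varepsilon(v),\qquad f_\varepsilon(s)=\beta(s/\varepsilon)(1-2s^2)+s_-^2 .$$
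Then $J_\varepsilon\le J$ on nonnegative functions.

The functional $J_\varepsilon$ satisfies the Palais–Smale condition. Indeed, $f_\varepsilon'(s)=-4s_+-2s_-+O_\varepsilon(1)$. Testing a Palais–Smale sequence with $1$ bounds it in $L^1$. Testing it with itself and interpolating then bounds it in $H^1$.

**Step 1: a set on which the energy is large.** Write $\bar v=(v-\varepsilon)_+$ and put
$$\Gamma(v)=\int\bar v\,x\in\mathbb R^3,\qquad G(v)=q(\bar v)-\sqrt\varepsilon\int\bar v^2+\varepsilon .$$
Suppose that $\Gamma(v)=0$ and $G(v)=0$. Then $\bar v\ne0$. Let $\mu=|\{\bar v>0\}|/4\pi$. Since $\bar v$ has no spherical harmonics of degree one,
$$(2+\sqrt\varepsilon)\int\bar v^2\ge\int|\nabla\bar v|^2\ge6\Big(\int\bar v^2-\frac1{4\pi}\Big(\int\bar v\Big)^2\Big)\ge6(1-\mu)\int\bar v^2 .$$
So $\mu\ge\frac23-\sqrt\varepsilon$. Using $G(v)=0$ once more, we get
$$J_\varepsilon(v)\ge4\pi\mu+q(\bar v)-4\varepsilon\int\bar v-8\pi\varepsilon^2\ge\frac{8\pi}3-C\sqrt\varepsilon . \tag{6.1}$$

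**Step 2: linking.** On the cylinder $Z=\{|b|\le N+1\}\times[0,M]$, consider the family $(b,s)\mapsto sv_b$. Its energy is at most $A$. For large $M$, its boundary values behave as follows.

- On the bottom, $J_\varepsilon=0$ and $G>0$.
- On the top, $J_\varepsilon\le0$ and $G<0$.
- On the side, $J_\varepsilon\le11\pi/5$. There $\Gamma$ is a nonnegative multiple of $g(b)$, and $G>0$ whenever $\Gamma=0$.

Extend $g$ from $\{|b|=N+1\}$ to a continuous $\mathbb R^3$-valued map on the ball. By linear interpolation, first in $\Gamma$ and then in $G$, the map $(\Gamma,G):\partial Z\to\mathbb R^4\setminus\{0\}$ is homotopic to $(g(b),M/2-s)$. Its degree is therefore $\pm(k-1)\ne0$.

So every continuous map $Z\to H^1$ with these boundary values meets the set of Step 1. By (6.1) and the min-max principle [St, Chapter II], $J_\varepsilon$ has a critical point $v_\varepsilon$ with
$$8\pi/3-C\sqrt\varepsilon\le J_\varepsilon(v_\varepsilon)\le A .$$

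**Step 3: the limit.** The function $v_\varepsilon$ solves $2\Delta v_\varepsilon=f_\varepsilon'(v_\varepsilon)$. Testing with its negative part shows that $v_\varepsilon\ge0$.

Harnack's inequality and gradient estimates at scale $\varepsilon$ give $|\nabla v_\varepsilon|\le C$ on $\{v_\varepsilon\le\varepsilon\}$. This set is nonempty, because $\int f_\varepsilon'(v_\varepsilon)=0$. On its complement $\Delta v_\varepsilon+2v_\varepsilon=0$, so $|\nabla v_\varepsilon|^2+v_\varepsilon^2$ is subharmonic there. Thus the $v_\varepsilon$ are uniformly bounded and uniformly Lipschitz.

A subsequence converges uniformly to some $v$, with $\Delta v+2v=0$ in $\{v>0\}$. Hence $q(v)=0$. Testing the equation with $v_\varepsilon$ gives $q(v_\varepsilon)\le0$, so the convergence is strong in $H^1$.

Integrating the equation gives $\int\varepsilon^{-1}\beta'(v_\varepsilon/\varepsilon)\le C$. So $\beta(v_\varepsilon/\varepsilon)$ is bounded in $BV$. It subconverges in $L^1$ to a function $\chi\ge1_{\{v>0\}}$ with values in $\{0,1\}$. Moreover,
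$$\int\chi=\lim J_\varepsilon(v_\varepsilon)\in[8\pi/3,A].$$

Passing to the limit in the inner variation identity, we obtain
$$\operatorname{div}\big[(|\nabla v|^2+\chi-2v^2)I-2\nabla v\otimes\nabla v\big]=0 .$$
We also have $\Delta v^2=2|\nabla v|^2-4v^2$. These are the tangential and radial parts of the identity that makes the homogeneous extension of $(v,\chi)$ a variational solution in $\mathbb R^3$. Its density lies in $[2/3,A/4\pi]$, so it is a cone by Lemma 2.2. ∎

## 7. The proofs of Theorems 1.1 and 1.2

**Proof of Theorem 1.1.** Let $u$ be a non-flat cone. Lemma 5.2 and Propositions 5.3 and 6.1 apply with any $A\in(\max(|D|,12\pi/5),4\pi)$, and they force $A\ge8\pi/3$. So $|D|\ge8\pi/3$.

The infimum $\theta$ of the densities of non-flat cones therefore lies in $[2/3,\theta_*]$. Cones are $1$-Lipschitz, so by (V3) and Lemma 2.2 the infimum is attained.

Let $u$ be any cone that attains it, and suppose that $u$ is not a rotation of $u_*$. Then Lemma 5.2 allows us to take $A<|D|$. Proposition 6.1 produces a non-flat cone of density less than $\theta$, a contradiction. ∎

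**Proof of Corollary 1.3.** By upper semicontinuity, $\Theta<\theta_*$ at all nearby free boundary points. Their nonzero blow-ups are cones by Lemma 2.2, and they are flat by Theorem 1.1. Apply Lemma 2.1. ∎

**Proof of Theorem 1.2.** A *pseudo-blow-up* of $\Omega$ is a limit $\Omega_\infty$ of domains $(\Omega-x_i)/r_i$, with $x_i\in\partial\Omega$ and $r_i\to0$. We use the following results of [AMT, Sections 6, 7 and 9], which build on [KT]. They hold for any chord-arc domain with $\log h\in\mathrm{VMO}(\sigma)$.

- Every pseudo-blow-up is a chord-arc domain, and its normalized Green function $U$ with pole at infinity is a $1$-Lipschitz variational solution.
- If every pseudo-blow-up is a half-space, then $\vec n\in\mathrm{VMO}(\sigma)$.

Assume (1.1). Volumes converge under pseudo-blow-up. So $\Omega_\infty$ fills at most a fixed fraction $\theta<\theta_*$ of every ball centered on its boundary.

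Let $y$ be a point of its reduced boundary, so that $\Theta(y)=1/2$. A blow-down of $U$ at $y$ has density $\Theta(y,\infty)\in[1/2,\theta]$. By Lemma 2.2 and Theorem 1.1, it is flat. So $\Theta(y,\cdot)$ is constant, and $U$ is homogeneous about $y$. Thus $U$ equals its blow-down, and $\Omega_\infty$ is a half-space.

Conversely, if $\vec n\in\mathrm{VMO}(\sigma)$, then every pseudo-blow-up has constant normal and is a half-space. The left side of (1.1) is then $1/2$.

It remains to evaluate (1.1) for the Alt–Caffarelli cone. Its complement is $Z_+\cup(-Z_+)$, where $Z_+$ is the convex cone over the cap $P=\{\omega_3\ge\theta_*\}$. Let $y\in\partial Z_+$ with $|y|=\epsilon\le1$. In polar coordinates,
$$|B(y,1)\setminus\Omega|=\frac23\int_P\Psi\big((y\cdot\omega)^2\big)\,d\omega,\qquad\Psi(z)=(1-\epsilon^2+z)^{1/2}(1-\epsilon^2+4z).$$
The function $\Psi$ is convex and increasing. The mean of $y\cdot\omega$ over $P$ is $\epsilon\theta_*(1+\theta_*)/2\geq\epsilon/\sqrt2$. Also $\Psi(\epsilon^2/2)\ge1$. By Jensen's inequality, the complement fills at least the fraction $1-\theta_*$ of the ball, with equality at $y=0$.

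For $|y|>1$, the convexity of $Z_+$ shows that the fraction in $B(y,1)$ is at least the fraction in $B(y,|y|)$, which has just been treated. ∎

## 8. Cones with any number of holes

We now prove Theorem 1.4. For $k=2$, rotate $u_*$. So let $k\ge3$. Convexity has long been used for the exterior Bernoulli problem; see [HS]. Here it controls the topology.

Let $\Lambda$ be the closed lune of angle $2\pi/k$ with vertices $\pm e_3$, centered at $e_1$. Consider the closed, geodesically convex sets $H$ with $e_1\in H\subset\Lambda$ that are symmetric under $x_2\mapsto-x_2$ and $x_3\mapsto-x_3$. Let $D_H$ be the complement of the $k$ rotated copies of $H$, and let $\lambda(H)$ be its first Dirichlet eigenvalue.

We maximize $|H|$ subject to $\lambda(H)\le2$.

**Step 1: the maximizer.** Small discs are admissible. The class is compact, and $\lambda$ is lower semicontinuous at sets with interior. So there is a maximizer $H$, and it has interior.

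The set $H$ does not meet $\partial\Lambda$. Otherwise, by symmetry and convexity, it would contain either the central meridian of $\Lambda$ or its whole equatorial arc. Every component of $D_H$ would then lie in a hemisphere and omit an open part of it, giving $\lambda(H)>2$.

So $D=D_H$ is a connected Lipschitz domain with $k$ holes. Let $u$ be its positive first eigenfunction, with $\int u^2=1$. The gradient of $u$ has nontangential limits and a nontangential maximal function in $L^2(\partial D)$ [JKe].

Dilations in the gnomonic chart at $e_1$ are admissible variations, so $\lambda(H)=2$. Let $\xi>0$ be their normal velocity on $\partial H$, and define $m>0$ by
$$\int_{\partial H}|\nabla u|^2\xi=m^2\int_{\partial H}\xi . \tag{8.1}$$
By Hadamard's formula, dilation increases $\lambda$ at $km^2$ times the rate at which it increases $|H|$. Both rates depend continuously on $H$, as their expressions by interior integrals show.

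Let $H'\subset H$ be admissible and close to $H$. Dilate $H'$ until its eigenvalue is $2$, and use the maximality of $H$. This gives, as $H'\to H$,
$$2-\lambda(H')\le(1+o(1))\,km^2\,|H\setminus H'| . \tag{8.2}$$

**Step 2: the slope at extreme points.** Let $p\in\partial H$, and let $C$ be a supporting great circle at $p$. Use Mercator coordinates $z$ in which $C=\{z_2=0\}$ and $H\subset\{z_2\le0\}$. Let $\psi$ be a cutoff with small support, equal to $1$ near $p$. The Poisson representation of $\psi u$ gives, near $p$,
$$\frac{u(z)}{z_2}=\frac1\pi\int\frac{(\psi u)(y,0)}{|z-(y,0)|^2}\,dy+G(z). \tag{8.3}$$
Here $G$ is Hölder continuous, with uniform bounds, and depends continuously on $C$ and $u$.

Let $\alpha(p)\in(0,\infty]$ be the value of the right side at $z=p$. It is the normal slope of $u$. It is infinite at corners of $H$, for every choice of $C$, and it equals $|\nabla u|$ almost everywhere. By Fatou's lemma, it is lower semicontinuous.

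Suppose that $p$ is an extreme point of $H$. Then a great circle $C'$ cuts from $H$ an arbitrarily small cap containing $p$. Remove this cap and its mirror images to obtain $H'$. If $p$ lies on a symmetry axis, cut perpendicularly to that axis. Let $u'$ be the normalized eigenfunction of $D_{H'}$.

Fix a number $a$ with $0<a<\alpha(p)$. Apply (8.3) to $u'$ and $C'$, and use Fatou's lemma. When the cap is small, we get $u'\ge a\operatorname{dist}(\cdot,C')$ on the cap, and $|\nabla u|\ge a$ a.e. on its part of $\partial H$.

By the divergence theorem, the integral of $\operatorname{dist}(\cdot,C')$ over that part of $\partial H$ is at least $1-o(1)$ times the area of the cap. Green's identity then gives
$$(2-\lambda(H'))\int uu'=k\int_{\partial H}u'|\nabla u|\ge(1-o(1))\,ka^2\,|H\setminus H'| .$$
Comparing with (8.2), we conclude that $\alpha(p)\le m$. In particular, $H$ has no corners.

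**Step 3: the slope on segments.** Let $I\subset\partial H$ be a maximal geodesic segment. Its endpoints are extreme. Since $u=0$ on $I$, formula (8.3) and monotone convergence show that $\alpha$ is continuous on the closed segment.

The integral in (8.3) is convex along $I$. So $\max_I\alpha\le m+o(1)$ as the length of $I$ tends to zero.

Suppose that $\sup\alpha>m$. Then the supremum is finite, and it is attained at an interior point $p$ of some segment. The harmonic map $X=\nabla u+ux$ has a nontangential maximal function in $L^2$, so it is the Poisson integral of its boundary values [Da]. Hence $|X|$ attains its maximum at $p$.

Near $p$ the function $u$ is smooth and the boundary is geodesic, so $\partial_\nu|X|^2=2u_\nu u_{\nu\nu}=0$. By Hopf's lemma $X$ is constant. Then $u$ is linear and $D$ is a hemisphere, which is impossible.

Therefore $\alpha\le m$ everywhere, and $|X|\le m$. By (8.1), $|\nabla u|=m$ almost everywhere on $\partial D$. The divergence theorem shows that the homogeneous extension of $u/m$ is a variational solution. By Lemma 2.2, it is a cone. It has exactly $k$ holes and the required symmetry. ∎

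## References

- [AC] H. W. Alt, L. A. Caffarelli, *Existence and regularity for a minimum problem with free boundary*, J. Reine Angew. Math. 325 (1981).
- [AMT] J. Azzam, M. Mourgoglou, X. Tolsa, *The one-phase problem for harmonic measure in two-sided NTA domains*, Anal. PDE 10 (2017).
- [BCN] H. Berestycki, L. A. Caffarelli, L. Nirenberg, *Uniform estimates for regularization of free boundary problems*, in Analysis and Partial Differential Equations, Dekker, 1990.
- [CJK] L. A. Caffarelli, D. Jerison, C. E. Kenig, *Global energy minimizers for free boundary problems and full regularity in three dimensions*, Contemp. Math. 350 (2004).
- [Da] B. E. J. Dahlberg, *On the Poisson integral for Lipschitz and $C^1$ domains*, Studia Math. 66 (1979).
- [De] B. Devyver, *Index of the critical catenoid*, Geom. Dedicata 199 (2019).
- [DS] D. De Silva, *Free boundary regularity for a problem with right hand side*, Interfaces Free Bound. 13 (2011).
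- [FS] A. Fraser, R. Schoen, *Sharp eigenvalue bounds and minimal surfaces in the ball*, Invent. Math. 203 (2016).
- [HKM] C. Hines, J. Kolesar, P. McGrath, *New homogeneous solutions for the one-phase free boundary problem*, arXiv:2509.09409.
- [HS] A. Henrot, H. Shahgholian, *Existence of classical solutions to a free boundary problem for the $p$-Laplace operator. I*, J. Reine Angew. Math. 521 (2000).
- [JK] D. Jerison, N. Kamburov, *Free boundaries subject to topological constraints*, Discrete Contin. Dyn. Syst. 39 (2019).
- [JKe] D. Jerison, C. E. Kenig, *The Neumann problem on Lipschitz domains*, Bull. Amer. Math. Soc. 4 (1981).
- [JP] D. Jerison, K. Perera, *Higher critical points in an elliptic free boundary problem*, J. Geom. Anal. 28 (2018).
- [KT] C. E. Kenig, T. Toro, *Poisson kernel characterization of Reifenberg flat chord arc domains*, Ann. Sci. École Norm. Sup. 36 (2003).
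- [KW] D. Kriventsov, G. S. Weiss, *Rectifiability, finite Hausdorff measure, and compactness for non-minimizing Bernoulli free boundaries*, arXiv:2306.10131.
- [MN] F. C. Marques, A. Neves, *Min-max theory and the Willmore conjecture*, Ann. of Math. 179 (2014).
- [PZ] D. Parise, J. J. Zhu, *Uniqueness of free boundary minimal annuli*, arXiv:2609.17512.
- [Ro] A. Ros, *The Willmore conjecture in the real projective space*, Math. Res. Lett. 6 (1999).
- [So] R. Souam, *Schiffer's problem and an isoperimetric inequality for the first buckling eigenvalue of domains on $S^2$*, Ann. Global Anal. Geom. 27 (2005).
- [St] M. Struwe, *Variational Methods*, 4th ed., Springer, 2008.
- [Ur] F. Urbano, *Minimal surfaces with low index in the three-dimensional sphere*, Proc. Amer. Math. Soc. 108 (1990).
- [We] G. S. Weiss, *Partial regularity for weak solutions of an elliptic free boundary problem*, Comm. Partial Differential Equations 23 (1998).
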